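# Learning Intersections of Ellipsoids Using Two Rounds of Inverse Moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to learn an intersection of $k$ ellipsoids, or of any $k$ convex quadratic constraints, from labeled standard Gaussian examples in $\mathbb R^p$. The best previous algorithms take time $p^{O(k)}$ even at constant error. We reduce the exponent of $p$ to an absolute constant. Two rounds of first and second inverse moments replace the predictors by $\mathrm{poly}(k/\delta)$ quadratic features at a cost of $\delta$ in error. This step runs in fully polynomial time with $\widetilde O(p^2)\,\mathrm{poly}(k/\delta)$ examples. We also prove that a convex set defined by $k$ quadratic inequalities has Gaussian surface area $O(\sqrt{\log 2k})$, which is sharp. At constant error, the resulting learner is polynomial in $p$ and quasi-polynomial in $k$. A statistical query lower bound shows that error $\varepsilon$ requires complexity exponential in a power of $\min(k,1/\varepsilon)$.

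## 1. Introduction

The aim of learning a set $K\subset\mathbb R^p$ is to predict $y=1\{x\in K\}$ from independent copies of $(x,y)$. We take $x\sim N(0,I_p)$ and
$$K=\{x:q_1(x)\le0,\dots,q_k(x)\le0\},\tag{1}$$
where the $q_i$ are unknown polynomials.

When the $q_i$ are affine, Vempala (2010) showed that the first two moments of the positive examples locate the relevant directions; see also Diakonikolas et al. (2018). The running time is then a fixed polynomial in $p$ times a function of $k$ and the error $\varepsilon$. An ellipsoid can depend on all $p$ directions, so this reduction does not apply to it.

Two bounds are known for quadratic $q_i$. Polynomial regression takes time $p^{O(k^2/\varepsilon^2)}$ (Klivans et al., 2008; Kane, 2011). Diakonikolas et al. (2026) recently obtained $p^{O(k)}2^{O_k(\log^3(1/\varepsilon))}$. They also proved that statistical query algorithms need $p^{\Omega(k)}$ when nonconvex constraints are allowed. These results leave open whether ellipsoids behave like halfspaces or like general quadrics.

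This article settles that question. Intersections of $k$ convex quadratic constraints can be learned in time
$$p^{O(1)}\,\mathcal E(k,\varepsilon),\qquad 
\mathcal E(k,\varepsilon)=\exp\Big(C\min\big\{k^5\log^3(2/\varepsilon),\ \varepsilon^{-4}\log^3(2k/\varepsilon)\big\}\Big).\tag{2}$$
Statistical query algorithms need complexity $\exp(c\min\{k,\varepsilon^{-2/3}\})$.

We take three ideas from Diakonikolas et al. (2026): finding linear features before quadratic ones, comparing regular residual features with Gaussians, and finishing with a hinge-type regression. Their first step uses moments of degree $O(k)$. We show that under convexity two moments suffice in each round, and that the whole reduction has polynomial cost. Spectral recovery of quadratic features that are assumed to be regular is also studied by Tabanelli et al. (2026).

Section 2 fixes notation and lists the results we quote. Section 3 gives two consequences of convexity. Section 4 presents the algorithm, and Section 5 the lower bound. A discussion follows, and all proofs are in the Appendix.

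## 2. Learning Context

### 2.1 The Concept Class

A *quadratic* is a polynomial of degree at most two. Let $\mathcal C_k$ be the class of indicators of sets (1) in which every $q_i$ is a convex quadratic. Ellipsoids, paraboloids, slabs and halfspaces are all allowed. We assume nothing about their centers, ranks or condition numbers.

The letters $C,c$ denote positive absolute constants. For random variables, $\|\cdot\|_r$ is the $L^r$ norm and $\langle\cdot,\cdot\rangle$ is the $L^2$ inner product. We normalize $\|q_i\|_2=1$, replacing a zero polynomial by $-1$. Then
$$\|\nabla^2q_i\|_F^2\le \mathrm E|\nabla q_i|^2\le2 .$$
For a subspace $W$, we write $P_W$ for the orthogonal projection. The vector $x^W$ is $x$ with $P_Wx$ replaced by an independent copy. We count arithmetic operations and treat eigendecomposition and convex quadratic programming as polynomial-time primitives.

### 2.2 Known Results

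The Gaussian surface measure of a piece $S$ of a hypersurface is the integral of the standard normal density over $S$. For a convex set $K$ with nonempty interior, $\Gamma(K)$ is the Gaussian surface measure of $\partial K$. Besides textbook facts, we use the following.

- **(F1)** A nonzero quadratic satisfies $\Pr(|q|\le t\|q\|_2)\le C\sqrt t$ (Carbery and Wright, 2001).
- **(F2)** A polynomial of degree $d$ in Gaussian variables satisfies $\|P\|_r\le(r-1)^{d/2}\|P\|_2$ for $r\ge2$ (hypercontractivity).
- **(F3)** If $K$ is closed, convex and of positive measure, there is a Lipschitz map $T$ such that $T(x)$ has the law of $x$ given $x\in K$. Its derivative is symmetric with $0\preceq DT\preceq I$ almost everywhere (Caffarelli, 2000).
- **(F4)** For such $K$, the projection $P$ of $1_K$ onto polynomials of degree at most $D$ satisfies $\mathrm E(1_K-P)^2\le C\,\Gamma(K)/\sqrt D$ (Klivans et al., 2008).
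- **(F5)** Let $S$ be a random $m\times m$ matrix with $0\preceq S\preceq RI$ and $\mathrm ES\preceq I$, and let $t\le1$. The average of $n$ independent copies is within $t$ of $\mathrm ES$ in operator norm, except with probability $2m\exp(-cnt^2/R)$ (Tropp, 2012).

## 3. Two Consequences of Convexity

### 3.1 Surface Area

Nazarov's bound for $k$ halfspaces is $O(\sqrt{\log 2k})$ (Nazarov, 2003; see Klivans et al., 2008). Kane (2011) proved an $O(1)$ bound for one quadric, which gives $O(k)$ for (1). Combining Nazarov's normal rays with Kane's crossing count, we obtain:

**Theorem 1.** *Suppose that $q_1,\dots,q_k$ are arbitrary quadratics and that the set (1) is convex with nonempty interior. Then $\Gamma(K)\le C\sqrt{\log 2k}$.*

Cubes of measure $1/2$ show that the order is optimal. By the agnostic learning theorem of Klivans et al. (2008), these sets can also be learned with arbitrary label noise to excess error $\varepsilon$ in time $p^{O(\log(2k)/\varepsilon^4)}$.

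### 3.2 Inverse Moments Detect Influential Directions

The next lemma is a version of Vempala's (2010) variance lemma. Its proof uses (F3) in the manner of De Philippis and Figalli (2017).

**Lemma 1.** *Let $g\in\mathcal C_k$ and $\dim W\le d$, where $d\ge1$. Suppose that every unit $v\in W$ satisfies*
$$|\mathrm E[g(x)\,v'x]|\le\sigma,\qquad |\mathrm E[g(x)((v'x)^2-1)]|\le\sigma .$$
*Then $\Pr(g(x)\ne g(x^W))\le Ck(d\sigma)^{1/7}$.*

Directions that can be resampled can also be frozen:

**Lemma 2.** *Let $g\in\mathcal C_k$ have normalized constraints $q_i$, let $f$ be any Boolean function, and let $\dim W\le d$. There is $z\in W$ with $|z|^2\le4d$ such that every $q_i(P_{W^\perp}x+z)$ has $L^2$ norm at least $c/k^2$, and*
$$\Pr\big(g(P_{W^\perp}x+z)\ne f(x)\big)\le4\Pr\big(g(x^W)\ne f(x)\big).$$

## 4. Learning with Two Rounds of Inverse Moments

### 4.1 Residual Features

Given a subspace $V$, write $s=P_Vx$ and $w=P_{V^\perp}x$. The space of *residual features* is
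$$\mathcal R=\{\theta\text{ quadratic}:\mathrm E(\theta\mid s)=0\},$$
with the $L^2$ inner product. Put
$$\|\theta\|_*=\sup_{|v|=1}\|\partial_v\theta\|_2 .$$
Features with small $\|\cdot\|_*$ behave like Gaussian variables independent of $s$. Results of this type appear in De et al. (2014) and Diakonikolas et al. (2026). We prove the form we need by the standard interpolation argument (Nourdin and Peccati, 2012).

**Lemma 3.** *Let $\rho_1,\dots,\rho_n\in\mathcal R$ satisfy $\|\rho_j\|_2\le1$ and $\|\rho_j\|_*\le\eta$. Let $Z$ be a centered Gaussian vector, independent of $x$, with the covariance of $\rho$. Let $F(s,z)$ be smooth in $z$, with $F$ and its $z$-derivatives of polynomial growth.*

*(a) If $\|\partial_{ij}F(s,\sqrt t\rho+\sqrt{1-t}Z)\|_2\le\Lambda$ for all $i,j$ and $t\in[0,1]$, then*
$$|\mathrm EF(s,\rho)-\mathrm EF(s,Z)|\le n^2\eta\Lambda .$$

*(b) If the $z$-derivatives of orders one to four are bounded by $\Lambda$, then every unit $\theta\in\mathcal R$ satisfies*
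$$\mathrm E[\theta F(s,\rho)]=\sum_j\langle\theta,\rho_j\rangle\,\mathrm E\partial_jF(s,Z)+O(n^3\eta\Lambda),$$
$$\mathrm E[(\theta^2-\mathrm E(\theta^2|s))F(s,\rho)]=\sum_{i,j}\langle\theta,\rho_i\rangle\langle\theta,\rho_j\rangle\,\mathrm E\partial_{ij}F(s,Z)+O(n^4\eta\Lambda).$$

### 4.2 Algorithm for Feature Reduction

Each round pools a first inverse moment with a non-centered second one, as in Ye and Yang (2008) and Diakonikolas et al. (2018). Given $\delta\in(0,1)$, set $h=(\delta/2k)^{C_0}$ for a large absolute constant $C_0$, and set $\tau=h^{23}$. Each round uses $\lceil p^2\log^3(2p)\,h^{-47}\rceil$ fresh examples.

1. Compute the sample versions $\hat\mu,\hat N$ of
$$\mu=\mathrm E(yx),\qquad N=\mathrm E[y(xx'-I)].$$
Let $V$ be spanned by $\hat\mu$ and the eigenvectors of $\hat N$ whose eigenvalues exceed $2\tau$ in absolute value.

2. Let $\Phi(x)$ list an orthonormal basis of the corresponding $\mathcal R$. Compute the sample versions $\hat\ell,\hat Q$ of
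$$\ell=\mathrm E(y\Phi),\qquad Q=\mathrm E\big[y\big(\Phi\Phi'-\mathrm E(\Phi\Phi'\mid s)\big)\big].$$
Let $U\subset\mathcal R$ be spanned by $\hat\ell$ and the eigenvectors of $\hat Q$ whose eigenvalues exceed $h^{1/5}$ in absolute value.

3. Return $\mathcal F=\{\text{quadratics in }s\}+U$.

The conditional expectation in Step 2 does not involve $y$ and is an explicit quadratic function of $s$.

**Theorem 2.** *Let $y=f(x)$ with $f\in\mathcal C_k$. The algorithm runs in time $\mathrm{poly}(p,k,1/\delta)$. With probability at least $0.95$, we have $\dim\mathcal F\le(2k/\delta)^C$, and both of the following hold.*

*(a) There are $\tilde q_1,\dots,\tilde q_k\in\mathcal F$ with $\Pr(y\ne1\{\max_i\tilde q_i\le0\})\le\delta$.*

*(b) For every integer $D\ge1$, some polynomial $P$ of degree at most $D$ in elements of $\mathcal F$ satisfies*
$$\mathrm E(y-P)^2\le C\sqrt{\log(2k)/D}+(2kD)^{CD}\delta .$$

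### 4.3 From Features to a Classifier

On a fresh sample, minimize the average of the convex loss $(1-(2y-1)P)_+^2$ over polynomials $P$ of degree at most $D$ in a basis of $\mathcal F$. Output $1\{\hat P>0\}$, where $\hat P$ is the minimizer. The two parts of Theorem 2 lead to two choices of $(\delta,D)$, which give the two terms in (2).

**Theorem 3.** *For every $\varepsilon\in(0,1/2)$, the class $\mathcal C_k$ can be learned to error $\varepsilon$ with probability at least $0.9$. The learner uses $p^2\log^3(2p)\,\mathcal E(k,\varepsilon)$ examples and time $p^{C}\mathcal E(k,\varepsilon)$.*

Up to logarithms, the sample size grows with $p$ like the number of parameters of one ellipsoid.

## 5. A Hard Example

For a unit vector $u$, put $\Delta=p^{-1/2}$ and intersect the $4p+1$ ellipsoids
$$|x|^2-\tfrac12(u'x-j\Delta)^2\le p,\qquad j=-2p,\dots,2p.$$
The constraint with $j=0$ forces $|x|\le\sqrt{2p}$, so the point of $\Delta\mathbb Z$ nearest to $u'x$ is among those listed. The intersection is therefore
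$$K_u=\big\{x:|x|^2\le p+\tfrac12\operatorname{dist}(u'x,\Delta\mathbb Z)^2\big\}.\tag{3}$$
Thus a convex set can carry a periodic pattern along a hidden direction. Such patterns are a familiar source of hardness (Diakonikolas et al., 2017; Bruna et al., 2021).

A statistical query of tolerance $t$ specifies a function $\varphi(x,y)\in[-1,1]$ and receives its expectation to within $t$.

**Theorem 4.** *Let $p_0=\lfloor c\min\{k,\varepsilon^{-2/3}\}\rfloor\ge C$ and $p\ge p_0$. Suppose that an algorithm learns $\mathcal C_k$ to error $\varepsilon$ with probability $2/3$, using $M$ statistical queries of tolerance $t$. Then $M/t^2\ge2^{cp_0}$.*

## 6. Discussion

Convexity of the constraints removes $k$ from the exponent of the dimension. The remaining factor in (2) is exponential in a power of $\min(k,1/\varepsilon)$, up to logarithmic factors in the exponent. Theorem 4 shows that statistical query algorithms cannot avoid a factor of this form.

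We have not determined the best powers, and the lower bound concerns statistical queries only. The classifier we output need not be an intersection of ellipsoids. Theorem 1 needs only the set to be convex, so it covers second-order cone constraints. Our proofs of Theorems 2 and 3 use convexity of each $q_i$.

## Appendix

**Proof of Theorem 1.** Let $m=\lceil C_1\log 2k\rceil\ge2$ with $C_1$ large. Adding dummy coordinates, we may assume $p\ge m+2$.

The boundary is semialgebraic. Up to a null set it consists of relatively open smooth pieces, each contained in the zero set of a nonconstant $q_i$. The gradient of $q_i$ can vanish on a whole piece only if $q_i$ is plus or minus the square of an affine function. In that case we use the affine function instead. After choosing signs, we have a list of at most $2k$ quadratics with the following property: near almost every boundary point, $\partial K=\{q=0\}$ for some $q$ on the list, and $G=\nabla q\ne0$ points outward.

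Fix a $q$ that occurs in this way, and let $A$ be its Hessian. The principal curvatures $\kappa_j\ge0$ are the eigenvalues of the compression of $A/|G|$ to $G^\perp$. Hence $A$ has at most one negative eigenvalue. Choose orthonormal coordinates with
$$G_j=a_jx_j+b_j,\qquad a_1\ge\dots\ge a_p,\qquad a_{p-1}\ge0 .$$
Put $I=\{1,\dots,m,p\}$ and $J=\{m+1,\dots,p-1\}$. Define $\tilde G_j=(a_m/a_j)G_j$ for $j\le m$, with $0/0=0$. Set $\tilde G_j=G_j$ for $j\in J$ and $\tilde G_p=0$. Then $|\tilde G|\le|G|$ and
$$\sigma^2:=\mathrm E|\tilde G|^2\ge ma_m^2+\sum_J(a_j^2+b_j^2).$$
Consider the centered quadratics
$$Z_1=\frac1m\sum_I(x_j^2-1),\qquad Z_2=\frac{|\tilde G|^2}{\sigma^2}-1,\qquad Z_3=\frac{\sum_J(x_jG_j-a_j)}{\sigma\sqrt m},$$
taking $Z_2=Z_3=0$ if $\sigma=0$. Each has $\operatorname{Var}Z\le\mathrm E|\nabla Z|^2\le8/m$ and $\|\nabla^2Z\|_{\rm op}\le2/m$. Bernstein's inequality for Gaussian quadratics gives $\Pr(|Z|\ge1/4)\le2e^{-cm}$. Call a regular point of $\{q=0\}$ *bad* if some $|Z_i|\ge1/2$, and *good* otherwise.

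*Bad points.* Let $x_\phi=x\cos\phi+\bar x\sin\phi$, where $\bar x$ is an independent copy of $x$. The position and velocity of this curve are independent standard Gaussians. By Rice's formula, its expected number of visits to the bad set over $[0,2\pi)$ is $2\sqrt{2\pi}$ times the Gaussian surface measure of that set. Almost surely $q(x_\phi)$ has at most four zeros. The surface measure is therefore at most the probability of a visit.

If $\sup_\phi|Z(x_\phi)|\ge1/2$, then either $|Z(x_0)|\ge1/4$ or
$$\int_0^{2\pi}|\partial_\phi Z(x_\phi)|\,1\{|Z(x_\phi)|\ge1/4\}\,d\phi\ge1/4 .$$
By the Markov and Cauchy–Schwarz inequalities, this has probability at most $Ce^{-cm}$. All bad points together have surface measure at most $Cke^{-cm}\le1$.

*Good points.* At a good boundary point we have $|G|\ge\sigma/\sqrt2$ and $\sum_Ix_j^2\le2m$. Therefore
$$x'G-\sum_Ja_j\le\sqrt{2m}\,|G|+\tfrac12\sigma\sqrt m\le3\sqrt m\,|G|.$$
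Eigenvalue interlacing and $\log(1+t)\ge t-t^2/2$ give, for $r\ge0$,
$$\prod_j(1+r\kappa_j)\ge\prod_J\Big(1+\frac{ra_j}{|G|}\Big)\ge\exp\Big(r\sum_J\frac{a_j}{|G|}-r^2\Big).$$
The Gaussian mass of the outward normal ray, per unit of Gaussian surface measure, is thus
$$\int_0^\infty\prod_j(1+r\kappa_j)\,e^{-r\,x'G/|G|-r^2/2}\,dr\ge\int_0^\infty e^{-3\sqrt m\,r-3r^2/2}\,dr\ge\frac c{\sqrt m}.$$
These rays are disjoint because $K$ is convex. So the good boundary points have total surface measure at most $C\sqrt m$. ∎

**Proof of Lemma 1.** Let $K=\{g=1\}$ and $\alpha=\Pr(x\in K)$. The probability to be bounded is at most $\min(1,2\alpha)$, so we may assume $d\sigma\le1$ and $\alpha>\sigma$.

Take $T$ from (F3). Put $R(x)=x-T(x)$ and $b=P_W\mathrm ET$, so that $\alpha|b|^2\le\sigma^2/\alpha\le\sigma$. Summing over an orthonormal basis of $W$, put
$$\Delta=\sum_v\big(1-\operatorname{Var}(v'T)\big).$$
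The hypotheses give $\alpha\Delta\le d\sigma+\alpha|b|^2$.

By the Gaussian Poincaré inequality, $\operatorname{Var}(v'T)\le\mathrm E|DT\,v|^2\le1-\mathrm E\,v'DR\,v$. Since $0\preceq DR\preceq I$, it follows that $\mathrm E\|DR\,P_W\|_F^2\le\Delta$. Applying the Poincaré inequality along $W$, and then on the whole space, we get
$$\mathrm E|R(x)-R(x^W)|^2\le2\Delta,\qquad \mathrm E|P_WR|^2\le\Delta+|b|^2 .$$

Let $X=P_{W^\perp}T(x)+P_Wx^W$. This vector has the law of $x^W$ given $x\in K$, so its density relative to the Gaussian law is at most $1/\alpha$. Also
$$X-T(x^W)=P_{W^\perp}\big(R(x^W)-R(x)\big)+P_WR(x^W).$$
Hence $\alpha\,\mathrm E|X-T(x^W)|^2\le\alpha(3\Delta+|b|^2)\le7d\sigma$.

We have $T(x^W)\in K$. If $X\notin K$ and $|X-T(x^W)|\le t$, convexity gives $0<q_i(X)\le t|\nabla q_i(X)|$ for some $i$. For $t\le1$, (F1) and Markov's inequality show that under the Gaussian law
$$\Pr(|q_i|\le t|\nabla q_i|)\le\Pr(|q_i|\le t^{2/3})+\Pr(|\nabla q_i|>t^{-1/3})\le Ct^{1/3}.$$
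Therefore
$$\Pr(g(x)\ne g(x^W))=2\alpha\Pr(X\notin K)\le14\,d\sigma/t^2+Ckt^{1/3}.$$
Take $t=(d\sigma)^{3/7}$, or let $t\to0$ if $\sigma=0$. ∎

**Proof of Lemma 2.** Draw $z$ from the standard Gaussian law on $W$. By Markov's inequality, the bound on $|z|$ and the bound on the error each fail with probability at most $1/4$.

If the restriction of $q_i$ has norm below $\beta$, then $|q_i|\le2\beta$ with conditional probability at least $3/4$. By (F1), such values of $z$ have probability at most $C\sqrt\beta$. With $\beta=c/k^2$, the union of these events over $i$ has probability at most $1/4$. So some $z$ meets all three requirements. ∎

**Proof of Lemma 3.** Every $\theta\in\mathcal R$ has the form
$$\theta=\beta(s)'w+\tfrac12(w'Bw-\operatorname{tr}B),$$
with $\beta$ affine and $B$ symmetric. The affine vector field $u_\theta=\beta(s)+Bw/2$ satisfies $\|Du_\theta\|_F^2\le\mathrm E|u_\theta|^2\le\|\theta\|_2^2$. Integration by parts in $w$ gives
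$$\mathrm E(\theta H\mid s)=\mathrm E(u_\theta'\nabla_wH\mid s).\tag{4}$$

For $\rho\in\mathcal R$, write $[\theta,\rho]=u_\theta'\nabla_w\rho$. By (4), its mean is $\langle\theta,\rho\rangle$. Its gradient is $(Du_\theta)'\nabla_w\rho+\nabla^2\rho\,u_\theta$, and each of these terms has $L^2$ norm at most $\|\theta\|_2\|\rho\|_*$. The Poincaré inequality yields
$$\big\|[\theta,\rho]-\langle\theta,\rho\rangle\big\|_2\le2\|\theta\|_2\|\rho\|_* .\tag{5}$$

(a) Put $Z_t=\sqrt t\rho+\sqrt{1-t}Z$. By (4) and integration by parts in $Z$,
$$\frac d{dt}\mathrm EF(s,Z_t)=\frac12\sum_{i,j}\mathrm E\Big[\big([\rho_i,\rho_j]-\langle\rho_i,\rho_j\rangle\big)\,\partial_{ij}F(s,Z_t)\Big].$$
Now apply (5) and integrate over $t$.

(b) By (4), $\mathrm E(\theta F)=\sum_j\mathrm E([\theta,\rho_j]\,\partial_jF)$. The first formula follows from (5) and from (a) applied to $\partial_jF$.

For the second, put $\theta_2=[\theta,\theta]-\mathrm E(\theta^2\mid s)$. By (4) it belongs to $\mathcal R$, and by (F2) its norm is at most $C$. Applying (4) with $H=\theta F$ gives
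$$\mathrm E[(\theta^2-\mathrm E(\theta^2|s))F]=\mathrm E(\theta_2F)+\sum_j\mathrm E\big(\theta\,[\theta,\rho_j]\,\partial_jF\big).$$
By (5) and the first formula for $\partial_jF$, the sum equals the stated main term up to $O(n^4\eta\Lambda)$.

By the first formula again, it remains to show that $\langle\theta_2,\rho_j\rangle=\mathrm E([\theta,\theta]\rho_j)$ is $O(\eta)$. For affine functions $a=a_0+v'x$ and $\bar a=\bar a_0+\bar v'x$, integration by parts gives
$$|\mathrm E(a\bar a\rho_j)|=|a_0\,\mathrm E\partial_{\bar v}\rho_j+\mathrm E(\bar a\,\partial_v\rho_j)|\le2\eta\|a\|_2\|\bar a\|_2 .$$
Sum this over the coordinates of $u_\theta$ and $\nabla_w\theta$, and use the Cauchy–Schwarz inequality. ∎

**Proof of Theorem 2.** Write $a\lesssim b$ for $a\le Ck^Cb$. These constants do not depend on $C_0$, which is fixed last.

*Step 1: sampling error.* Let $\Phi$ list $m\le2p^2$ orthonormal quadratics. Let $S$ be $y\Phi\Phi'$ or $y\,\mathrm E(\Phi\Phi'|s)$. Then $S\succeq0$ and $\mathrm ES\preceq I$. By (F2), $\|v'Sv\|_2\le9$ for unit $v$, and
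$$\Pr(\operatorname{tr}S>Cm\log^2n)\le n^{-2}.$$
Truncating at this level changes $\mathrm ES$ by at most $9/n$ in operator norm. With probability $1-1/n$ it changes none of $n$ sample values. By (F5), $n\ge Cm\,t^{-2}\log^3(2m/t)$ examples give error at most $t$ with probability $0.999$. First moments are handled by Chebyshev's inequality. So with probability at least $0.95$, all four estimates $\hat\mu,\hat N,\hat\ell,\hat Q$ have error at most $\tau$. We work on this event.

We have $\|N\|_F^2=\mathrm E[y(x'Nx-\operatorname{tr}N)]\le\sqrt2\|N\|_F$. Hence $\dim V\le1+2/\tau^2$. Every unit $v\perp V$ satisfies $|v'\mu|\le\tau$ and $|v'Nv|\le3\tau$. Lemma 1 now gives
$$\Pr(f(x)\ne f(x^W))\lesssim h\quad\text{whenever }W\perp V\text{ and }\dim W\le2kh^{-16}.\tag{6}$$

*Step 2: making the residuals regular.* Let $A_i=\nabla^2q_i$. The matrix $\sum_iP_{V^\perp}A_i^2P_{V^\perp}$ has trace at most $2k$. Let $W_1$ be spanned by its eigenvectors with eigenvalue above $h^{16}$, so that (6) applies to $W_1$. Freeze $W_1$ by Lemma 2 and renormalize. This gives $f_1\in\mathcal C_k$ with $\Pr(f_1\ne f)\lesssim h$, whose Hessians satisfy $\|A_i^{(1)}P_{V^\perp}\|_{\rm op}\lesssim h^8$.

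Let $b_i^{(1)}$ be the linear coefficient vectors of these new constraints, and let $W_2=\operatorname{Span}\{P_{V^\perp}b_i^{(1)}\}$. By (6),
$$\Pr(f_1(x^{W_2})\ne f(x))\le\Pr(f_1\ne f)+\Pr(f(x^{W_2})\ne f(x))\lesssim h.$$
Freeze $W_2$ at a point $z$ given by Lemma 2. The $V^\perp$ component of the new linear coefficient vector is a projection of $A_i^{(1)}z$, so its norm is $\lesssim h^8$.

After renormalizing, we have $f_2\in\mathcal C_k$ with $\Pr(f_2\ne f)\lesssim h$. Its constraints split as
$$a_i(s)+r_i,\qquad r_i\in\mathcal R,\qquad \|a_i\|_2^2+\|r_i\|_2^2=1,\qquad \|r_i\|_*\lesssim h^8 .$$
Here $a_i$ is the conditional mean of a convex quadratic given $s$, so it is convex. The last bound holds because a constraint with gradient $Ax+b$ has $\nabla r_i=(A-P_VAP_V)x+P_{V^\perp}b$.

*Step 3: the second round.* Let $\zeta$ be a standard Gaussian vector in $\operatorname{Span}\{r_i\}$, independent of $x$. Put $Z_i=\langle r_i,\zeta\rangle$ and
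$$g(s,\zeta)=1\{a_i(s)+Z_i\le0\text{ for all }i\}.$$
As a function of the Gaussian vector $(s,\zeta)$, $g$ belongs to $\mathcal C_k$.

Fix a smooth $\psi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let
$$F(s,z)=\prod_i\psi\big((a_i(s)+z_i)/h\big).$$
By (F1),
$$\|y-F(s,r)\|_2+\|g-F(s,Z)\|_2\lesssim h^{1/4}.\tag{7}$$
Define
$$\ell_0=\sum_j\mathrm E\partial_jF(s,Z)\,r_j,\qquad Q_0=\sum_{i,j}\mathrm E\partial_{ij}F(s,Z)\,r_i\otimes r_j .$$
Combining Step 1, (7), (F2), and Lemma 3(b) with $\Lambda=Ch^{-4}$, we obtain
$$|\hat\ell-\ell_0|+\|\hat Q-Q_0\|_{\rm op}\lesssim h^{1/4}.$$
For large $C_0$ this error is below $h^{1/5}$. Since $Q_0$ has rank at most $k$, we get $\dim U\le k+1$. The bound on $\dim\mathcal F$ follows.

Consider the map $L(t,\theta)=t\ell_0+Q_0\theta$ from $\mathbb R\oplus\mathcal R$ to $\mathcal R$. The definition of $U$ gives $\|(I-P_U)L\|_{\rm op}\le3h^{1/5}$. The formulas for $\ell_0$ and $Q_0$ give $\|L\xi\|_*\lesssim h^6|\xi|$.

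Let $U_0\subset\operatorname{Span}\{r_i\}$ be spanned by the left singular vectors of $L$ with singular value above $h^{1/8}$. Each unit $u\in U_0$ equals $L\xi$ for some $|\xi|\le h^{-1/8}$. Therefore
$$\|u\|_*\lesssim h^5,\qquad \|u-P_Uu\|_2\le3h^{3/40}.\tag{8}$$

*Step 4: discarding the other features.* Let $W$ be the orthogonal complement of $U_0$ in $\operatorname{Span}\{r_i\}$, and let $v\in W$ be a unit vector. Gaussian integration by parts gives
$$\mathrm E[F(s,Z)\langle v,\zeta\rangle]=\langle\ell_0,v\rangle,\qquad \mathrm E[F(s,Z)(\langle v,\zeta\rangle^2-1)]=\langle v,Q_0v\rangle .$$
Both are at most $h^{1/8}$ in absolute value. By (7), Lemma 1 applies to $g$ and $W$ with $\sigma\lesssim h^{1/8}$.

Put $u_i=P_{U_0}r_i$. Lemma 2 gives constants $c_i$ such that
$$\bar g=1\{a_i(s)+c_i+\langle u_i,\zeta\rangle\le0\text{ for all }i\}$$
has constraints of norm at least $c/k^2$ and satisfies $\Pr(\bar g\ne g)\lesssim h^{1/56}$.

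Let $\bar f=1\{a_i(s)+c_i+u_i(x)\le0\text{ for all }i\}$. Its constraints have the same norms as those of $\bar g$. Smooth them with $\psi$ as before to get $\bar F$. By (F1), the expectation of $F+\bar F-2F\bar F$ is within $Ck^C\sqrt h$ of $\Pr(g\ne\bar g)$ at the Gaussian arguments. It is equally close to $\Pr(f_2\ne\bar f)$ at the arguments $(r,u)$. By (8) and Lemma 3(a), these two expectations differ by $\lesssim h^3$. Hence
$$\Pr(\bar f\ne y)\lesssim h^{1/56}.\tag{9}$$

Now set $\tilde q_i=a_i+c_i+P_Uu_i\in\mathcal F$. By (8), (F1) and Chebyshev's inequality, replacing $u_i$ with $P_Uu_i$ changes the sign of the constraint with probability $\lesssim\sqrt t+h^{3/20}/t^2$, for any $t>0$. Take $t=h^{1/20}$. The total error is then $\lesssim h^{1/56}$, which is at most $\delta$ for large $C_0$. This proves (a).

*Step 5: polynomial approximation.* Let $e=(e_j)$ be an orthonormal basis of $U_0$. Regard $\bar g$ and $\bar F$ as functions of $s$ and $z=(\langle e_j,\zeta\rangle)_j$. Let $P(s,z)$ be the projection of $\bar g$ onto polynomials of degree at most $D$. By Theorem 1 and (F4),
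$$\mathrm E(P-\bar g)^2\le C\sqrt{\log(2k)/D}.$$
This is trivially true if $\bar g=0$ almost surely.

Expand $P=\sum_\alpha P_\alpha(s)H_\alpha(z)$ in normalized Hermite polynomials. There are at most $(k+1)^D$ terms, and $\|P_\alpha\|_2\le1$. Suppose that the coordinates of $z$ are replaced by any quadratics in Gaussian variables with norm at most one. By Hölder's inequality and (F2), $P$ and its $z$-derivatives of order at most two then have $L^4$ norm at most $B=(2kD)^{CD}$.

Apply Lemma 3(a) to $(P-\bar F)^2$. Replacing $z$ by $e(x)$ changes its expectation by $\lesssim B^2h^3$. Next, (8), (F2) and integration along the segment from $e$ to $P_Ue$ give
$$\|P(s,e)-P(s,P_Ue)\|_2\lesssim Bh^{3/40}.$$
Together with (9) and the smoothing errors, these bounds prove (b) for the polynomial $P(s,P_Ue)$. ∎

**Proof of Theorem 3.** Put $Y=2y-1$. Suppose that some polynomial $P$ of degree at most $D$ in elements of $\mathcal F$ satisfies
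$$\mathrm E(1-YP)_+^2\le C\varepsilon.\tag{10}$$
These polynomials form a space of dimension at most $n_0=(2k/\delta)^{CD}$. Draw $Cn_0/\varepsilon^2$ examples. By Markov's inequality, the minimum empirical loss is $O(\varepsilon)$ with probability $0.98$. A misclassified example has loss at least one. The Vapnik–Chervonenkis bound for linear classifiers then shows that, with failure probability a further $0.02$, the output has error $O(\varepsilon)$. Rescaling $\varepsilon$ finishes the argument. It remains to establish (10) for two choices of $(\delta,D)$.

*First choice.* Take $D=\lceil\log(2k)/\varepsilon^2\rceil$ and $\delta=\varepsilon(2kD)^{-CD}$. If $P$ is the polynomial from Theorem 2(b), then $2P-1$ satisfies (10). Here $\log n_0=O(\varepsilon^{-4}\log^3(2k/\varepsilon))$.

*Second choice.* We use Newman's (1964) rational approximation, as applied to intersections by Beigel et al. (1995) and Klivans and Servedio (2004). Let
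$$\beta=c(\varepsilon/k)^2,\qquad J=\lceil C_2k\log(2k/\varepsilon)\rceil,\qquad \rho=2^{-J},\qquad l=\lceil\log_9 8k\rceil .$$
Define
$$a(t)=\prod_{j=-J}^J(t-2^j)^{2l},\qquad e(t)=\frac{a(-t)}{a(t)+a(-t)},\qquad m(t)=\Big(\frac t\beta\Big)^d\,\frac{a(t)+a(-t)}{a(-\beta)},$$
where $d=2l(2J+1)$ is the degree of $a$.

For $t\ge0$ we have $a(t)\le a(-t)$. For $t\in[\rho,1/\rho]$, some $j$ satisfies $|t-2^j|\le(t+2^j)/3$. So $e\ge1/2$ on $[0,\infty)$, and $0\le e\le1/(8k)$ on $[-1/\rho,-\rho]$. Also $m(t)\ge1$ for $|t|\ge\beta$, and for all $t$,
$$0\le m(t)\le2(|t|/\beta)^d(1+|t|/\beta)^d .$$

Let $t_i$ be the normalized $\tilde q_i$ from Theorem 2(a), and let $\tilde Y=\pm1$ be the label that they define. Put
$$P=2\prod_im(t_i)\Big(1-4\sum_ie(t_i)\Big).$$
This is a polynomial of degree at most $D=2kd$ in the $t_i$.

If all $|t_i|$ lie in $[\beta,1/\rho]$, then $\tilde YP\ge1$. By (F1) and Chebyshev's inequality, this event has probability at least $1-\varepsilon$. Moreover, $\tilde YP<0$ is possible only if some $|t_i|$ lies outside $[\rho,1/\rho]$.

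Let $M=\prod_i(1+|t_i|/\beta)$. We always have $|P|\le8k2^kM^{2d}$. On the event $\tilde YP<0$ we have
$$|P|\le8k2^k(\rho/\beta)^dM^{3d}.$$
Hölder's inequality and (F2) give $\|M\|_{8d}\le H:=(16kd/\beta)^k$. Therefore
$$\|P\|_4\le H^{3d},\qquad \|P\,1\{\tilde YP<0\}\|_2\le(\rho H^5)^d .$$
Since $\log H\le Ck(\log(2k/\varepsilon)+\log C_2)$, a large $C_2$ makes $\rho H^5\le\varepsilon$.

The event $Y\ne\tilde Y$ adds at most $(1+H^{3d})^2\sqrt\delta$ to the loss. Thus (10) holds with $\delta=\varepsilon^2H^{-12d}$. For this choice,
$$\log n_0=O\big(k^4\log^2(2k)\log^3(2k/\varepsilon)\big)=O\big(k^5\log^3(2/\varepsilon)\big).\qquad∎$$

**Proof of Theorem 4.** Extra coordinates can be left unused, so take $p=p_0$. Choose a set of $n=\lfloor2^{c_1p}\rfloor$ unit vectors with pairwise $|u'v|\le1/2$, where $c_1$ is a small absolute constant. Let $f_u$ be the indicator of (3). It belongs to $\mathcal C_k$.

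On the sphere of radius $r$, $f_u$ is a $\Delta$-periodic function of $u'x$. Let $\lambda(r)$ be its average over one period. Then $\lambda=1$ for $r^2\le p$, and $\lambda=0$ for $r^2\ge p+\Delta^2/8$. In between,
$$\lambda(r)=1-2\sqrt{2(r^2-p)}/\Delta .$$
Put $g_u=f_u-\lambda(|x|)$. On each sphere,
$$g_u=\sum_{j\ne0}c_j(r)e^{2\pi ij\,u'x/\Delta},\qquad \sum_{j\ne0}|c_j(r)|^2=\lambda(r)(1-\lambda(r)).$$
The $\chi^2_p$ density is of order $p^{-1/2}$ near $p$. Hence $\kappa:=\mathrm E[\lambda(1-\lambda)]\ge c_2p^{-3/2}$.

Let $\nu=p/2-1$. The average of $e^{i\xi'x}$ over the sphere of radius $r$ is
$$\Gamma(\nu+1)\,\big(2/(r|\xi|)\big)^\nu J_\nu(r|\xi|),$$
where $\Gamma$ now denotes the gamma function and $J_\nu$ the Bessel function. Since $|J_\nu|\le1$ and $\Gamma(\nu+1)\le\nu^\nu$, its modulus is at most $(\sqrt p/|\xi|)^\nu$ for $r\ge\sqrt p$.

For $u\ne v$ we have $|ju-j'v|\ge|j'|/\sqrt2$. For $u=v$ this distance is $|j-j'|$. Consider the Gram matrix of all the exponentials on such a sphere. The absolute values of its off-diagonal entries have row sums at most $4n4^{-\nu}\le1/2$. Integrating over $r$, we get
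$$\frac\kappa2\sum_ua_u^2\le\Big\|\sum_ua_ug_u\Big\|_2^2\le\frac{3\kappa}2\sum_ua_u^2\tag{11}$$
for all real $a_u$.

The lower bound in (11) gives $\Pr(f_u\ne f_v)\ge\kappa$. This exceeds $2\varepsilon$ when the constant defining $p_0$ is small. So any hypothesis has error at most $\varepsilon$ for at most one $u$.

Consider the reference law in which $\Pr(y=1\mid x)=\lambda(|x|)$. Under $f_u$, the expectation of a query $\varphi$ differs from its reference value by $\langle\varphi(\cdot,1)-\varphi(\cdot,0),g_u\rangle$. By the upper bound in (11), the squares of these differences sum to at most $6\kappa\le2$. The reference value is therefore a valid answer for all but $2/t^2$ of the directions.

Let the oracle return the reference value whenever it is valid. For each setting of its internal randomness, the algorithm then succeeds for at most $2M/t^2+1$ directions. Averaging gives $2M/t^2+1\ge2n/3$, which proves the theorem. ∎
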